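# A uniform type-preserving bijection between noncrossing and nonnesting partitions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Type-preserving bijections between noncrossing and nonnesting partitions are known for the classical root systems, with a separate construction for each family. We give one construction that works for every Weyl group and every Fuss parameter, with a case-free proof. We realize both sides as solution sets of polynomial systems and deform one system into the other. Along the way we prove the intermediate form of the parking space conjecture of Armstrong, Reiner and Rhoades, and its Fuss analogue, for all irreducible real reflection groups.

## 1. Introduction

### 1.1 Definitions

Let $W$ be a finite irreducible real reflection group of rank $n$, with complexified reflection representation $V$, Coxeter element $c$ and Coxeter number $h$. The reflection length of $w$ is $\ell(w)=\operatorname{codim}V^w$. Fix $m\ge1$ and put
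$$p=mh+1,\qquad \kappa=p/h .$$

The set of *$m$-noncrossing partitions* [Ar] is
$$NC^m=\Big\{\pi=(w_0,\dots,w_m):\ w_0\cdots w_m=c,\ \sum_i\ell(w_i)=n\Big\}.$$
The *type* of $\pi$ is the conjugacy class of the parabolic subgroup $W_\pi$ that fixes $V^{w_0}$ pointwise. For $m=1$, the map $\pi\mapsto w_0$ identifies $NC^1$ with the usual noncrossing partitions.

Suppose $W$ is the Weyl group of a root system $\Phi$, whose roots we regard as linear forms. The set $NN^m$ of *$m$-nonnesting partitions* consists of the regions into which the hyperplanes $\beta=k$ ($\beta\in\Phi^+$, $1\le k\le m$) cut the dominant chamber. For a region $R$ put
$$\mathrm{Fl}(R)=\{\beta\in\Phi^+:\ \beta=m\text{ is a wall of }R\text{, and }\beta>m\text{ on }R\}.$$
The *type* of $R$ is the conjugacy class of the subgroup $W_R$ generated by the reflections in these roots. For $m=1$, the map $R\mapsto \mathrm{Fl}(R)$ identifies $NN^1$ with the antichains of the root poset.

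In the classical types, the type determines the block sizes.

### 1.2 Previous results

* **Type-preserving bijections.** For $m=1$, Athanasiadis [At1] gave one in type $A$. Fink and Giraldo [FG] and Kim [K] gave them in types $B$, $C$ and $D$. These constructions use the set-partition model of each family.
* **Equidistribution by type.** This was proved case by case for $m=1$ by Athanasiadis and Reiner [AR]. Douvropoulos and Josuat-Vergès [DJ] gave a case-free proof of the enumeration by type for all $m$. It proceeds by recursions, not by a bijection.
* **A uniform bijection.** Armstrong, Stump and Thomas [AST] gave a uniformly described bijection for $m=1$. It does not preserve type, and its proof is case by case.
* **The parking conjecture.** This conjecture [ARR, R1] refines the enumeration by type with a cyclic action. Its intermediate form was proved for the infinite families in [ARR, R1, R2]. According to [R2, Table 1], that form is open for $H_3,H_4,F_4,E_6,E_7,E_8$, and even the weak form is open for $E_7$ and $E_8$.

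To my knowledge, neither a uniform type-preserving bijection, even for $m=1$, nor a proof of the intermediate conjecture in all types has been given before.

### 1.3 New results

**Theorem A.** *Let $W$ be an irreducible Weyl group and $m\ge1$. The polynomial maps $\Theta_t:V\to V$, $t\in\mathbb C$, defined uniformly in (3.3), Proposition 4.6 and (5.1), have the following properties.*

1. *For all $t$ outside a finite set, which contains neither $0$ nor $1$, the map $\Theta_t$ has exactly $p^n$ zeros, all simple.*
2. *The zero set of $\Theta_0$ is a disjoint union of orbits $Wb_\pi$, indexed by $\pi\in NC^m$.*
3. *Follow the zero $b_\pi$ as $t$ runs from $0$ to $1$ along the real segment, passing just above any exceptional values. Move the endpoint into the dominant chamber by an element of $W$, and let $\Psi(\pi)$ be the region containing it. Then*
$$\Psi:NC^m\to NN^m$$
*is a type-preserving bijection.*

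For the second result, let $\mathrm{Park}^m$ be the set of pairs $[w,\pi]=(wW_\pi,\pi)$ with $w\in W$ and $\pi\in NC^m$. The group $W$ acts by left multiplication. Following [R1, R2], a generator $g$ of $\mathbb Z_{mh}$ acts by
$$g\,[w,(w_0,\dots,w_m)]=[\,w\hat w^{-1},\ (\hat ww_0\hat w^{-1},\hat w,w_1,\dots,w_{m-1})\,],\qquad \hat w=cw_mc^{-1}.\tag{1.1}$$

**Theorem B.** *For every irreducible real reflection group $W$ and every $m\geq1$, there is a $W$-equivariant homogeneous polynomial map $H:V\to V$ of degree $p$, with $H^{-1}(0)=\{0\}$, whose fixed-point scheme is reduced and is isomorphic to $\mathrm{Park}^m$ as a $W\times\mathbb Z_{mh}$-set. Here $g$ acts on $V$ by $e^{2\pi i/(mh)}$.*

This is the Intermediate Conjecture of [ARR, R1]. By [R2], it implies the Weak and the Generic Strong Conjectures. I do not prove the Strong Conjecture, which concerns every such map $H$.

The bijection $\Psi$ is defined by continuation of roots and is not a rule on diagrams. I do not claim that it agrees with the bijections of [FG] or [K].

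### 1.4 Inputs and credit

Beyond standard facts, the proofs use two results: Bessis's trivialization theorem (Theorem 3.2) and the description of $NN^m$ by minimal alcoves (Theorem 4.1). Both have case-free proofs for the groups considered here. No enumeration of $NC^m$ is assumed.

Several ideas come from elsewhere.

* The approach to the parking conjecture through Bessis's framework is due to Gordon and Ripoll and was pursued by Douvropoulos; see [D1].
* The matrices $S$ and $U$ below are Saito's flat metric [Sa] and Dubrovin's multiplication by the Euler field [Du]. I recall the suggestion to use this structure for the parking conjecture from Douvropoulos's research statements.
* The module in Section 4 is a form of Cherednik's perfect representation [C]. Its character is computed by an argument adapted from [BEG] and [DJO].
* Rhoades [R2] followed zeros along families of equivariant maps. In Section 5 we also deform the action of $W$, which is what lets the family reach the nonnesting side.

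## 2. Preliminaries

Let $P=\mathbb C[V]$. The following facts are standard [Hu]. The degrees of $W$ satisfy $d_1\le\dots\le d_{n-1}<d_n=h$, and there are $nh/2$ reflections. The $e^{2\pi i/h}$-eigenspace of $c$ is a line, spanned by a vector $v$ that lies on no reflecting hyperplane.

Choose real basic invariants and let $f=(f_1,\dots,f_n):V\to M=\mathbb C^n$ be the quotient map. Since $f_i(v)=f_i(cv)$, we have $f_i(v)=0$ for $i<n$. Scale $v$ so that
$$f(v)=e:=(0,\dots,0,1).$$

For a polynomial map $F:V\to V$ of degree at most $p$, let $F^{\rm top}$ be its part of degree $p$. Call $F$ *full* if it has at least $p^n$ isolated zeros.

**Lemma 2.1.** *If $F$ is full, then it has exactly $p^n$ zeros, all simple, and $F^{\rm top}$ vanishes only at $0$. Conversely, if $F^{\rm top}$ vanishes only at $0$ and all zeros of $F$ are simple, then $F$ is full.*

*Proof.* Homogenize the equations to degree $p$. Their intersection in $\mathbb P^n$ has at most $p^n$ irreducible components [F, Example 8.4.2]. So a full map has no further zeros, finite or at infinity. The remaining claims are Bézout's theorem. ∎

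## 3. The noncrossing system

In this section $W$ need not be crystallographic.

### 3.1 Local structure of the quotient

Let $J$ be the Jacobian matrix of $f$ in orthonormal coordinates. The matrix $G=JJ^{T}$ has invariant entries, so it is a function of $q\in M$.

Let $b\in V$ have stabilizer $W_b$, with irreducible factors $W_a$. Write $V=X\oplus\bigoplus_aV_a$, where $X=V^{W_b}$ and $V_a$ is the reflection representation of $W_a$. Local coordinates on $M$ at $f(b)$ are given by linear coordinates on $X$, centred at $b$, together with basic invariants of the $W_a$. Thus $J(b)$ is injective on $X$ and kills $X^\perp$. It follows that
$$\operatorname{im}G(f(b))=J(b)X,\qquad \dim\ker G(f(b))=\operatorname{rank}W_b.\tag{3.1}$$

Let $\tilde\eta$ be a $W_b$-equivariant holomorphic vector field near $b$, and let $\eta=J\tilde\eta$ be the induced field near $f(b)$. We use two observations.

**(L1)** We have $\tilde\eta(b)=0$ if and only if $\eta(f(b))=0$. Indeed, $\tilde\eta(b)\in X$.

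**(L2)** Suppose $\tilde\eta(b)=0$. By Schur's lemma, the derivative of $\tilde\eta$ at $b$ is an endomorphism $B$ on $X$ and a scalar $\lambda_a$ on each $V_a$. The eigenvalues of the derivative of $\eta$ at $f(b)$ are then those of $B$, together with the numbers $\lambda_ad$, where $d$ runs over the degrees of $W_a$.

To see (L2), order the local coordinates by degree. The nonlinear terms of $\tilde\eta$ raise degree, so the derivative of $\eta$ is block triangular. Its diagonal blocks come from the linear part of $\tilde\eta$.

### 3.2 Spectra and factorizations

The entry $G_{ij}$ has degree $d_i+d_j-2<2h$. Hence $G=G_0+q_nG_1$, where $G_0$ and $G_1$ do not involve $q_n$. The polynomial $\det G$ is a reduced equation of the discriminant and has degree $nh$. Its coefficient of $q_n^n$ is therefore the constant $\det G_1=\det G(e)$, which is nonzero because $v$ is regular.

We can thus define polynomial matrices
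$$U=GG_1^{-1}\ \text{ on }M,\qquad S=J^TG_1^{-1}J\ \text{ on }V.$$
They satisfy
$$U(q-ze)=U(q)-z,\qquad JS=UJ,\qquad S(wx)=wS(x)w^{-1}.\tag{3.2}$$
The entry $(G_1^{-1})_{ij}$ has degree $h+2-d_i-d_j$, so $S$ is homogeneous of degree $h$. Define
$$H(x)=S(x)^mx,\qquad \Theta_0(x)=H(x)-x.\tag{3.3}$$
These maps are $W$-equivariant and have real coefficients.

Let $\operatorname{Sp}(q)$ be the multiset of eigenvalues of $U(q)$. It records the points where the line $z\mapsto q-ze$ meets the discriminant. The eigenvalues are distinct for generic $q$, because $\det U$ is squarefree and monic in $q_n$.

For $z=re^{i\theta}$ with $\theta\in\mathbb R$ and $r$ large, rescaling and the inverse function theorem at $v$ give a unique solution of $f(x)=q-ze$ of the form
$$x_q(r,\theta)=r^{1/h}e^{i(\theta-\pi)/h}\,(v+o(1)).$$
It satisfies $x_q(r,\theta+2\pi)=c\,x_q(r,\theta)$.

Fix such a base point $(r,\theta)$. Continuation along a loop $\gamma$ in $\mathbb C\setminus\operatorname{Sp}(q)$ turns $x_q$ into $w_\gamma x_q$ for some $w_\gamma\in W$. With loops composed from left to right, $w_{\gamma\gamma'}=w_\gamma w_{\gamma'}$.

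A *distinguished system* is a family of simple paths from the base point to the distinct eigenvalues $u_1,\dots,u_k$, disjoint except at the base point. It is ordered so that the product of the associated counterclockwise loops is the large counterclockwise circle. The monodromies of these loops give a factorization $c=g_1\cdots g_k$. Along the $i$th path, $x_q$ tends to a point $b_i$ with $f(b_i)=q-u_ie$, and $g_i\in W_{b_i}$.

**Lemma 3.1** (cf. [B]). *The matrix $U(q)$ is diagonalizable. The multiplicity of $u_i$ is $\ell(g_i)$, and $W_{b_i}$ is the pointwise stabilizer of $V^{g_i}$.*

*Proof.* By (3.1) and (3.2),
$$n=\ell(c)\le\sum_i\ell(g_i)\le\sum_i\operatorname{rank}W_{b_i}=\sum_i\dim\ker(U(q)-u_i)\le n .$$
So equality holds throughout. ∎

**Theorem 3.2** (Bessis [B, Theorem 7.20]; see also [D2]). *Fix a multiset of $n$ complex numbers and a distinguished system for it. Then $q\mapsto(g_1,\dots,g_k)$ is a bijection from the points of $M$ with this spectrum to the factorizations $c=g_1\cdots g_k$ in which $\ell(g_i)$ is the multiplicity of $u_i$.*

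Bessis states this for multisets with sum zero and for one particular system of paths. Translation along $e$ removes the first restriction. A change of paths composes the map with Hurwitz moves, which are bijective.

His proof uses the fact that $c$ has $n!h^n/|W|$ shortest factorizations into reflections. This count now has case-free proofs for all real $W$, due to Michel (for Weyl groups), Douvropoulos, and Chapuy–Douvropoulos. See the introduction of [D2].

### 3.3 The zeros of $\Theta_0$

If $\psi$ is holomorphic near $\operatorname{Sp}(q_0)$, then $\xi_\psi(q)=\psi(U(q))\,e$ is a holomorphic vector field near $q_0$.

**Lemma 3.3.** *For any two such functions $\psi$ and $\varphi$,*
$$\xi_\psi\big(\operatorname{tr}\varphi(U)\big)=\operatorname{tr}\big((\varphi'\psi)(U)\big).$$

*Proof.* By continuity we may work at a point $q$ with distinct eigenvalues, which are then local holomorphic functions $u_1,\dots,u_n$. By (3.2), $du_i(e)=1$.

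Write $q-u_i(q)e=f(b)$ and $X=V^{W_b}$. The function $u_i$ is constant on the points $f(x)+u_i(q)e$ with $x\in X$ near $b$. So $du_i$ kills $J(b)X=\operatorname{im}(U(q)-u_i(q))$. Hence $du_i\circ U=u_i\,du_i$, and therefore $du_i(\xi_\psi)=\psi(u_i)$. ∎

The map $J^TG_1^{-1}e:V\to V$ is equivariant and homogeneous of degree $1$, so it equals $\lambda x$ for a scalar $\lambda$. Thus $Ue=\lambda Jx$. The function $\operatorname{tr}U$ is nonzero and homogeneous of degree $h$, so Lemma 3.3 with $\psi=\varphi=z$ gives $\lambda=1/h$. By (3.2),
$$JH=h\,U^{m+1}e,\qquad J\Theta_0=h\,(U^{m+1}-U)e.\tag{3.4}$$

**Proposition 3.4.** *The map $H$ vanishes only at $0$. The map $\Theta_0$ is full, and its zero set is*
$$Z_0=\{x:\ \text{every }u\in\operatorname{Sp}(f(x))\text{ satisfies }u^{m+1}=u\}.$$

*Proof.* For a polynomial $\psi$, we have $\xi_\psi(q)=0$ if and only if $\psi$ vanishes on $\operatorname{Sp}(q)$. The "if" direction holds because $U(q)$ is diagonalizable. For "only if", apply Lemma 3.3 with all polynomials $\varphi$.

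Together with (3.4) and (L1), this identifies $Z_0$. It also shows that $H(x)=0$ forces $U(f(x))=0$, and then $x=0$ by (3.1). By Lemma 2.1, it remains to show that the zeros of $\Theta_0$ are simple.

Let $q_0\in M$, and let $\mathbb C^n=\bigoplus_uE_u$ be the eigenspace decomposition of $U(q_0)$. Let $\chi_u$ be the function equal to $1$ near $u$ and to $0$ near the other eigenvalues. The field $\eta_u=\xi_{(z-u)\chi_u}$ vanishes at $q_0$. Let $L_u$ be its derivative there.

*Claim: $L_u$ kills $E_{u'}$ for $u'\ne u$, and restricts to an automorphism of $E_u$.*

After translating along $e$, we may assume $u=0$. Write $q_0=f(b)$ and use the notation of §3.1. Put $r=\dim E_0=\operatorname{codim}X$. Since $\eta_0=\chi_0(U)\eta_0$, the image of $L_0$ lies in $E_0$.

For $x\in X$ near $b$, the kernel of $U(f(x))$ has dimension $r$. So all $r$ eigenvalues near $0$ equal $0$, and $\eta_0(f(x))=0$. Hence $L_0$ kills
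$$J(b)X=\operatorname{im}U(q_0)=\bigoplus_{u'\ne0}E_{u'}.$$

The field $\eta_0$ is induced by the equivariant field $\tilde\eta=J^TG_1^{-1}\chi_0(U)e$, which vanishes on $X$ near $b$ by (L1). Let $\lambda_a$ be the scalar by which its derivative acts on $V_a$, and suppose that $\lambda_a=0$.

The subspace $X\oplus V_a$ is the fixed space of the other factors of $W_b$, so $\tilde\eta$ is tangent to it. The restriction of $\tilde\eta$ to this subspace vanishes to order at least $2$ at $b$. It therefore strictly raises the order of vanishing at $b$ of any nonzero function. But by Lemma 3.3, the functions $\sigma_k=\operatorname{tr}(U^k\chi_0(U))\circ f$ satisfy
$$\tilde\eta\,\sigma_k=k\sigma_k\qquad(k\ge1).$$
So every $\sigma_k$ vanishes on $X\oplus V_a$ near $b$, which means that $0$ is an eigenvalue of multiplicity $r$ there. A generic point of $X\oplus V_a$ has a stabilizer of rank $r-\dim V_a$. This contradicts (3.1) and diagonalizability.

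Hence every $\lambda_a$ is nonzero. By (L2), $L_0$ has $r$ nonzero eigenvalues, counted with multiplicity. This proves the claim.

Now let $x\in Z_0$, $q_0=f(x)$ and $\psi=z^{m+1}-z$. Near $q_0$ we have $\xi_\psi=\sum_u\psi_u(U)\eta_u$, where $\psi_u=\psi/(z-u)$. The derivative of $\xi_\psi$ at $q_0$ is therefore $\sum_u\psi'(u)L_u$. This is invertible by the claim, since $\psi$ has simple roots. By (3.4) and (L2), the derivative of $\Theta_0$ at $x$ is invertible. ∎

### 3.4 Labelling the zeros

Take the base point on the ray $\theta=-\pi/m$, and use the following paths.

* Path $0$ runs radially to $0$.
* For $1\le j\le m$, path $j$ runs clockwise along a large circle to $\theta=-2\pi j/m$, and then radially to $e^{-2\pi ij/m}$.

After a small perturbation, these paths form a distinguished system in the order $0,1,\dots,m$.

For $q\in f(Z_0)$, let $w_j$ be the monodromy for path $j$. It is $1$ if the endpoint is not an eigenvalue. By Proposition 3.4 and Theorem 3.2, the map $q\mapsto\pi=(w_0,\dots,w_m)$ is a bijection $f(Z_0)\to NC^m$.

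Let $b_\pi$ be the limit of $x_q$ along path $0$. Then $f(b_\pi)=q$, and the stabilizer of $b_\pi$ is $W_\pi$. This follows from Lemma 3.1, or from (3.1) if $0$ is not an eigenvalue. So we have a $W$-equivariant bijection
$$\mathrm{Park}^m\to Z_0,\qquad[w,\pi]\mapsto wb_\pi.\tag{3.5}$$

*Proof of Theorem B.* Only the cyclic action remains to be checked. Put $\varepsilon=e^{-2\pi i/(mh)}$. Let $q=f(b_\pi)$ and $q'=f(\varepsilon b_\pi)$, and let $\pi'=(w_0',\dots,w_m')$ be the label of $q'$. The asymptotic formula for $x_q$ gives
$$x_{q'}(r,\theta-2\pi/m)=\varepsilon\,x_q(r,\theta).$$
Hence $w'_{j+1}=w_j$ for $1\le j<m$.

Likewise, $w_1'$ is the monodromy of $x_q$ around $1$ along the ray $\theta=0$. Since $x_q(r,0)=c\,x_q(r,-2\pi)$, this monodromy is $cw_mc^{-1}=\hat w$. The product of the $w_j'$ is $c$, so $w_0'=\hat ww_0\hat w^{-1}$.

Finally, $\varepsilon^{-1}b_{\pi'}$ is the limit of $x_q$ along the ray $\theta=\pi/m$. Starting from a far point with $\theta=0$, the path to $0$ along this ray is homotopic to the counterclockwise loop around $1$ followed by the path along $\theta=-\pi/m$. Thus $\varepsilon^{-1}b_{\pi'}=\hat wb_\pi$, and
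$$\varepsilon\,wb_\pi=w\hat w^{-1}b_{\pi'}.$$

So (3.5) carries the action (1.1) to multiplication by $\varepsilon$. Complex conjugation preserves $Z_0$ and commutes with $W$. Composing (3.5) with it replaces $\varepsilon$ by $\varepsilon^{-1}$, as required. ∎

## 4. The nonnesting system

From now on $W$ is a Weyl group, with simple roots $\Pi=\{a_1,\dots,a_n\}$, highest root $\tilde\alpha$, coroot lattice $Q^\vee$ and affine Weyl group $\widetilde W$. An *affine root* is a function $\beta+k$ with $\beta\in\Phi$ and $k\in\mathbb Z$. Put $a_0=1-\tilde\alpha$. Let $s_i$ be the reflection in $a_i=0$, and let $A=\{a_0,\dots,a_n>0\}$ be the fundamental alcove.

### 4.1 A set of $p^n$ points

Let $o\in A$ be the point with $a_i(o)=1/h$ for all $i$. Then $(\beta+k)(o)=k+\operatorname{ht}(\beta)/h$. Consequently, for an affine root $a$,
$$a(o)=\kappa\iff a\in\{a_0+m,\dots,a_n+m\}.\tag{4.1}$$

The simplex $\Sigma=\{a_i+m\ge0\text{ for all }i\}$ is a translate of $p\bar A$ and is tiled by $p^n$ alcoves. Define
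$$Z_1=\{u^{-1}(o):\ u\in\widetilde W,\ uA\subset\Sigma\}.$$
This set has $p^n$ points, and no affine root vanishes at any of them.

**Theorem 4.1** (Athanasiadis [At2, §§3–4]; for $m=1$, Shi and Cellini–Papi; see also [T]). *Each $R\in NN^m$ contains a unique alcove $u_RA$ with $u_R$ of minimal length. The map $R\mapsto u_R^{-1}(0)$ is a bijection $NN^m\to Q^\vee\cap\Sigma$. A positive root $\beta$ lies in $\mathrm{Fl}(R)$ if and only if $\beta=m$ is a wall of $u_RA$ separating it from $A$.*

Put $y_R=u_R(o)\in R$. By (4.1), we have $\beta(y_R)=\kappa$ exactly when $\beta-m=a_i\circ u_R^{-1}$ for some $i$. Therefore
$$\mathrm{Fl}(R)=\{\beta\in\Phi:\beta(y_R)=\kappa\}.\tag{4.2}$$
This set is an antichain, because $y_R$ is strictly dominant.

Two points $u^{-1}(o)$ and $u'^{-1}(o)$ are $W$-conjugate exactly when $u(0)=u'(0)$. Let $\mu\in Q^\vee\cap\Sigma$ and $u(x)=\mu+w^{-1}x$, so that $u^{-1}(o)=w(o-\mu)$. We have $uA\subset\Sigma$ if and only if $w$ sends into $\Phi^+$ the linear part of each $a_i+m$ that vanishes at $\mu$. By (4.1), these linear parts are the roots $\beta$ with $\beta(o-\mu)=\kappa$.

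It follows that the nonempty intersections of $Z_1$ with $W$-orbits are exactly the distinct sets
$$B_R=\{wy_R:\ w\,\mathrm{Fl}(R)\subset\Phi^+\},\qquad R\in NN^m.\tag{4.3}$$

**Lemma 4.2** (Sommers [So]). *Every antichain $\Gamma\subset\Phi^+$ is $W$-conjugate to a subset of $\Pi$.*

*Proof.* We include a case-free argument. Pass to the parabolic subsystem $\Phi\cap\operatorname{span}\Gamma$. It then suffices to show that a spanning antichain in a possibly reducible root system is the set of simple roots.

If $\Gamma$ contains a simple root, then no other element of $\Gamma$ involves that root, and we conclude by induction on the rank.

Suppose $\Gamma$ contains no simple root. By $\mathfrak{sl}_2$-theory, a principal nilpotent element maps the span of the root vectors of height $k\ge 1$ onto the span of those of height $k+1$. So the roots of height $k+1$ can be matched to distinct roots of height $k$ below them. The non-simple positive roots are thus covered by as many chains as the Dynkin diagram has edges. This number is less than the rank, so $\Gamma$ cannot span. ∎

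In particular, $W_R$ is parabolic.

### 4.2 A deformed action of $W$

For an affine root $a$ with reflection $s_a$, put $\Delta_a\phi=(\phi-s_a\phi)/a$ for $\phi\in P$. For $\hbar\in\mathbb C$ and $0\le i\le n$, define
$$T_i^\hbar=s_i+\hbar\Delta_{a_i}.$$
These operators do not raise degree. The operators $T_1^\hbar,\dots,T_n^\hbar$ satisfy the Coxeter relations of $W$, as they come from the polynomial representation of the graded Hecke algebra [L].

We write $w\mapsto T_w^\hbar$ for the resulting action of $W$ on $P$. It is $P^W$-linear and depends polynomially on $\hbar$. On leading terms it agrees with the usual action.

If $a_i(y)\ne0$, then
$$(T_i^\hbar\phi)(y)=\Big(1-\frac{\hbar}{a_i(y)}\Big)\phi(s_iy)+\frac{\hbar}{a_i(y)}\,\phi(y).\tag{4.4}$$

For the rest of this section, put $T_i=T_i^\kappa$, and let $I\subset P$ be the ideal of $Z_1$.

**Lemma 4.3.** *The ideal $I$ is stable under $T_0,\dots,T_n$. As $W$-modules, $P/I=\bigoplus_R\mathbb C^{B_R}$ and $\mathbb C^{B_R}\cong\operatorname{Ind}_{W_R}^W1$.*

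*Proof.* Let $y=u^{-1}(o)\in Z_1$. The affine root $a_i\circ u^{-1}$ is positive on $uA$ and vanishes on the wall between $uA$ and $us_iA$. If $a_i(y)\ne\kappa$, then by (4.1) this wall is not a wall of $\Sigma$, so $s_iy\in Z_1$. Formula (4.4) now gives the stability of $I$ and the direct sum decomposition.

By Lemma 4.2, choose $w'$ with $K=w'\mathrm{Fl}(R)\subset\Pi$, and put $y=w'y_R$. Then $B_R$ consists of the points $wy$, where $w$ runs over the minimal representatives of $W/W_K$. By (4.2) and (4.4), evaluation at $y$ is a $W_K$-invariant functional on $\mathbb C^{B_R}$.

We show that this functional generates the dual module. A minimal representative $w\neq1$ can be written as $s_iw''$, where $w''$ is a shorter minimal representative. We have $a_i(w''y)\ne\kappa$, since otherwise $a_i\in w''K$ and so $-a_i\in wK$. By (4.4), a submodule containing evaluation at $w''y$ also contains evaluation at $wy$.

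So the dual module is a quotient of $\operatorname{Ind}_{W_K}^W1$ of the same dimension. Permutation modules are self-dual, and the lemma follows. ∎

### 4.3 Equations for $Z_1$

Let $I_{\le p}$ be the space of elements of $I$ of degree at most $p$.

**Lemma 4.4.** *The ideal $I$ has no nonzero element of degree less than $p$, and $I_{\le p}\cong V^*$ as a $W$-module.*

*Proof.* Let $\operatorname{gr}I$ be the ideal of leading forms of $I$, and put $\bar P=P/\operatorname{gr}I$. With the usual action, $\bar P$ is a graded $W$-module isomorphic to $P/I$.

*Step 1: $\operatorname{gr}I$ is stable under the Dunkl operators*
$$D_\lambda=\partial_\lambda-\kappa\sum_{\beta>0}\beta(\lambda)\Delta_\beta .$$

By linearity we may take $\lambda\in Q^\vee$. Let $\tau_\lambda=s_{i_1}\cdots s_{i_l}$ be a reduced word for translation by $\lambda$. Put $u_j=s_{i_1}\cdots s_{i_j}$ and $b_j=a_{i_j}\circ u_{j-1}^{-1}$. The $b_j$ are the affine roots that are positive on $A$ and negative on $A+\lambda$. Exactly $\max(0,-\beta(\lambda))$ of them have linear part $\beta$.

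Since $T_i=(1-\kappa\Delta_{a_i})s_i$, we have
$$T_{i_1}\cdots T_{i_l}=(1-\kappa\Delta_{b_1})\cdots(1-\kappa\Delta_{b_l})\,\tau_\lambda ,$$
where $(\tau_\lambda\phi)(y)=\phi(y-\lambda)$. Let $\phi\in I$ have degree $k$ and leading form $\bar\phi$. Then $(T_{i_1}\cdots T_{i_l}-1)\phi$ lies in $I$ and has degree at most $k-1$. Its part of degree $k-1$ is $-D_\lambda\bar\phi$, which therefore lies in $\operatorname{gr}I$.

*Step 2: a homotopy formula.* Take orthonormal coordinates $x_j$. Let $D_j$ be the corresponding Dunkl operators, and let $\epsilon_j$ and $\iota_j$ be exterior multiplication and contraction on $\Lambda V^*$. On $\bar P\otimes\Lambda V^*$, graded by total degree, put
$$\delta=\sum_jx_j\otimes\iota_j,\qquad d=\sum_jD_j\otimes\epsilon_j .$$
Let $\Omega=\sum_{\beta>0}(1-s_\beta)$, acting diagonally. We claim that
$$d\delta+\delta d=\deg-\kappa\Omega.\tag{4.5}$$

The ordinary derivatives contribute $\deg$. For the term of a root $\beta$, choose coordinates with $\beta$ proportional to $x_1$, and write $s=s_\beta$. The operator $x_1^{-1}(1-s)\otimes\epsilon_1$ anticommutes with $x_j\otimes\iota_j$ for $j\ne1$. Its anticommutator with $x_1\otimes\iota_1$ is
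$$(1+s)\otimes\epsilon_1\iota_1+(1-s)\otimes\iota_1\epsilon_1=1-s\otimes s .$$
This proves (4.5).

*Step 3: the graded character.* The central element $\Omega$ acts on each irreducible representation $\rho$ by a scalar $\Omega_\rho$. By (4.5), $\rho$ can occur in the homology of $\delta$ only in total degree $\kappa\Omega_\rho$. Taking graded Euler characteristics, we obtain integers $n_\rho$ such that
$$\operatorname{ch}\bar P(z,w)\,\det(1-zw)=\sum_\rho n_\rho\,z^{\kappa\Omega_\rho}\operatorname{tr}\rho(w).\tag{4.6}$$

If $\det(1-w)\ne0$, then $w$ lies in no proper parabolic subgroup. By Lemma 4.3, its trace on $\bar P$ is then $\nu=\#\{R:W_R=W\}$. So at $z=1$ the left side of (4.6) equals $\nu\det(1-w)$ for every $w$. Hence
$$\sum_\rho n_\rho\,\rho=\nu\sum_k(-1)^k\Lambda^kV^* .$$

Taking traces shows that $\Omega$ acts on $V^*$ by $h$. Each $1-s_\beta$ acts on $\Lambda V^*$ as a derivation, so $\Omega$ acts on $\Lambda^kV^*$ by $kh$. The right side of (4.6) is therefore $\nu\det(1-z^pw)$. Setting $z=0$ gives $\nu=1$, and so
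$$\operatorname{ch}\bar P(z,w)=\frac{\det(1-z^pw)}{\det(1-zw)} .$$
Thus $\operatorname{gr}I$ is zero in degrees below $p$ and is a copy of $V^*$ in degree $p$. Taking leading forms is then a $W$-isomorphism from $I_{\le p}$ onto this copy. ∎

**Lemma 4.5.** *The common zero set $Y$ of $I_{\le p}$ is finite.*

*Proof.* The space $I_{\le p}$ is stable under every $T_i$. By (4.4),
$$y\in Y\ \text{ and }\ a_i(y)\ne\kappa\quad\Longrightarrow\quad s_iy\in Y.\tag{4.7}$$
(If $a_i(y)=0$, this is trivial.) Fix $y\in Y$, and put $\Gamma=\{\beta\in\Phi:\beta(y)\in\kappa+\mathbb Z\}$.

Suppose that all roots in $\Gamma$ are positive on some nonempty open real cone. Take $\lambda\in Q^\vee$ in that cone, and use the notation of Step 1 above. The linear part of each $b_j$ is negative on $\lambda$, so it is not in $\Gamma$. Hence $a_{i_j}(u_{j-1}^{-1}y)=b_j(y)\ne\kappa$ for all $j$. Repeated use of (4.7) gives $y-\lambda\in Y$. These points are Zariski dense in $V$, which contradicts $I_{\le p}\ne0$.

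By Gordan's theorem, there is therefore a nontrivial relation $\sum_{\beta\in\Gamma}k_\beta\beta=0$ with all $k_\beta\ge0$. We may assume it is supported on one irreducible component $\Phi'$ of the root system $\{\beta\in\Phi:h\beta(y)\in\mathbb Z\}$.

The roots of $\Phi'$ are real at $y$. Choose an alcove of $\Phi'$ whose closure contains $\operatorname{Re}y$, and let $a_0',\dots,a_r'$ be its simple affine roots. They satisfy $\sum_j n_ja_j'=1$, where the $n_j$ are positive integers whose sum is the Coxeter number $h'$ of $\Phi'$.

For each $\beta$ with $k_\beta>0$, let $a_\beta$ be the affine root with linear part $\beta$ and $a_\beta(y)=1/h$. It is positive on the chosen alcove, so it is a nonnegative integer combination of the $a_j'$. Only those $a'_j$ with $a_j'(y)\le1/h$ can occur in it. The function $\sum k_\beta a_\beta$ is a positive constant, so every $a_j'$ occurs in some $a_\beta$. Hence
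$$1=\sum_jn_ja_j'(y)\le h'/h .$$

Now consider the highest root of $\Phi'$ for the positive system $\Phi'\cap\Phi^+$. Its height in $\Phi'$ is $h'-1\ge h-1$, and its height in $\Phi$ is at least as large. So this root is $\tilde\alpha$, and every simple root of $\Phi'$ is simple in $\Phi$. Since $\tilde\alpha$ involves every element of $\Pi$, we get $\Phi'=\Phi$.

Thus $h\beta(y)\in\mathbb Z$ for all $\beta\in\Phi$ and all $y\in Y$. So $Y$ is a countable algebraic set, and hence finite. ∎

We regard polynomial maps $V\to V$ as elements of $P\otimes V$. Call such a map *$\hbar$-equivariant* if it is fixed by $T_w^\hbar\otimes w$ for all $w\in W$.

**Proposition 4.6.** *There is a unique polynomial map $\Theta_1:V\to V$ of degree $p$ that vanishes on $Z_1$ and whose leading part is $W$-equivariant and fixes $v$. This map is $\kappa$-equivariant and full, and its zero set is $Z_1$.*

*Proof.* By Lemma 4.4, an element of $I_{\le p}\otimes V$ is $\kappa$-equivariant if and only if its leading part is equivariant. By Schur's lemma, such elements form a line.

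The coordinates of a nonzero $F$ on this line span $I_{\le p}$. Its zero set is finite by Lemma 4.5 and contains the $p^n$ points of $Z_1$. So $F$ is full. By Lemma 2.1, its zero set is $Z_1$ and $F^{\rm top}(v)\ne0$.

The vector $F^{\rm top}(v)$ is an eigenvector of $c$ with eigenvalue $e^{2\pi ip/h}=e^{2\pi i/h}$. It is thus a nonzero multiple of $v$, and exactly one rescaling of $F$ has $F^{\rm top}(v)=v$. ∎

## 5. Proof of Theorem A

For $t\in\mathbb C$, define
$$\Theta_t=\frac1{|W|}\sum_{w\in W}\big(T_w^{t\kappa}\otimes w\big)\big((1-t)\Theta_0+t\Theta_1\big).\tag{5.1}$$
This agrees with the earlier definitions at $t=0$ and $t=1$. The map $\Theta_t$ is $t\kappa$-equivariant, has degree at most $p$, and depends polynomially on $t$.

Let $\mathcal U$ be the set of $t$ for which $\Theta_t$ has $p^n$ distinct simple zeros. It is constructible by Chevalley's theorem, and open in the usual topology by the implicit function theorem. It contains $0$ and $1$ by Propositions 3.4 and 4.6. Its complement in $\mathbb C$ is therefore finite.

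By Lemma 2.1, $\Theta_t$ has no other zeros for $t\in\mathcal U$. So the zero sets $Z_t$ form a $p^n$-sheeted covering of $\mathcal U$. This proves part 1. Part 2 is (3.5).

For $t\in\mathcal U$, call a nonempty intersection of $Z_t$ with a $W$-orbit a *packet*.

**Step 1: each packet carries a $W$-module.** Put $\hbar=t\kappa$. The coordinates of $\Theta_t$ span a subspace of $P$ that is stable under the $T^\hbar_w$. The identity
$$T_i^\hbar(\phi\phi')=(s_i\phi)\,T_i^\hbar\phi'+\hbar(\Delta_{a_i}\phi)\,\phi'$$
shows that the ideal they generate is also stable. The zeros are simple, so the quotient by this ideal is the space $\mathbb C^{Z_t}$ of functions on $Z_t$. Thus $\mathbb C^{Z_t}$ is a $W$-module.

Since $T_i^\hbar\phi-\phi=(\hbar-a_i)\Delta_{a_i}\phi$, the invariants of the deformed action on $P$ are the ordinary invariants $P^W$. By averaging, the invariants of $\mathbb C^{Z_t}$ are the restrictions of elements of $P^W$. These are exactly the functions that are constant on packets. Hence
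$$\#\{\text{packets of }Z_t\}=\dim(\mathbb C^{Z_t})^W.\tag{5.2}$$
The action is $P^W$-linear, so $\mathbb C^B$ is a submodule for each packet $B$.

**Step 2: continuation preserves packets and their modules.** Near $t_0\in\mathcal U$, label the zeros continuously as $y_1(t),\dots,y_N(t)$, where $N=p^n$. This identifies $\mathbb C^{Z_t}$ with $\mathbb C^N$.

Choose polynomials $\phi_1,\dots,\phi_N$ such that the matrix $(\phi_j(y_i(t)))$ is invertible at $t_0$, and hence near $t_0$. The matrix of $w$ on $\mathbb C^N$ is
$$\big((T_w^{t\kappa}\phi_j)(y_i(t))\big)\cdot\big(\phi_j(y_i(t))\big)^{-1},$$
which is continuous in $t$. The integer (5.2) is the trace of the averaging operator, so it is locally constant.

Zeros that lie in different $W$-orbits at $t_0$ remain in different orbits for $t$ near $t_0$. So the partition of $\{1,\dots,N\}$ into packets at $t$ refines the partition at $t_0$. The two partitions have the same number of parts, so they coincide.

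For each packet $B$, the multiplicity of any irreducible representation in $\mathbb C^B$ is now a continuous integer-valued function of $t$. So the isomorphism class of $\mathbb C^B$ is locally constant.

**Step 3: comparing the endpoints.** At $t=0$, the packets are the orbits $Wb_\pi$ for $\pi\in NC^m$, and their modules are $\operatorname{Ind}_{W_\pi}^W1$. At $t=1$, the packets are the sets $B_R$ of (4.3) for $R\in NN^m$, and their modules are $\operatorname{Ind}_{W_R}^W1$ by Lemma 4.3.

The dominant conjugate of any point of $B_R$ is $y_R\in R$. So $\Psi$ is the map on packets induced by continuation. By Step 2 it is a bijection, and for $R=\Psi(\pi)$ we have
$$\operatorname{Ind}_{W_\pi}^W1\cong\operatorname{Ind}_{W_R}^W1 .$$

Write $\pi=(w_0,\dots,w_m)$. The element $w_0\in W_\pi$ has nonzero trace on the left side, so it lies in some conjugate of $W_R$. That conjugate is parabolic, and any parabolic subgroup containing $w_0$ contains $W_\pi$. The two modules have the same dimension, so $|W_\pi|=|W_R|$. Hence $W_\pi$ and $W_R$ are conjugate, and $\Psi$ preserves type. ∎

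The proof applies to any path from $0$ to $1$ in $\mathcal U$. The path in Theorem A only fixes a definite choice.

**Example.** In rank one, take the positive root as the coordinate $y$, with $f=y^2$ and $v=1$. Then $\kappa=m+\frac12$, and
$$\Theta_t=(y-t\kappa)\Big((1-t)(y^{2m}-1)+t\prod_{j=1}^m\big(y^2-(j-\tfrac12)^2\big)\Big).$$
The zero $y=0$ has label $(c,1,\dots,1)$, of type $W$. It moves to $m+\frac12$, which lies in the region $y>m$, the only region of type $W$. The $m$ free orbits move to the pairs $\pm(j-\frac12)$. These give the $m$ bounded regions, which have trivial type.
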